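\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}

\title{A Linear Bound for Zeros of Systems of\\ $p$-adic Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Artin's conjecture predicts that $r$ quadratic forms over a $p$-adic field have a common non-trivial zero once there are more than $4r$ variables. Since the work of Leep (\emph{J. Reine Angew. Math.}, 1984), the best bounds valid for all $p$ have been asymptotic to $2r^2$, and it has been open whether a number of variables proportional to $r$ is enough.

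We show that it is: $16r$ variables suffice if $p$ is odd, and $18r$ suffice if $p=2$. The main ingredient is a non-vanishing theorem for products of quadratic forms in a truncated polynomial algebra, which yields non-singular zeros over every finite field. We give applications to function fields, to $p$-adic quartic forms, and to rational points on intersections of quadrics.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines the order of growth, in $r$, of the number of variables needed to solve $r$ homogeneous quadratic equations over a $p$-adic field.

By a \emph{$p$-adic field} we mean a finite extension of $\Q_p$. A system of quadratic forms over a field $K$ is \emph{anisotropic} if its only common zero over $K$ is the zero vector. Let $\beta(r;K)$ be the supremum of the number of variables in an anisotropic system of $r$ quadratic forms over $K$. Every $p$-adic field has an anisotropic form in four variables, and $r$ copies of it in disjoint variables show that $\beta(r;K)\geq 4r$.

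\begin{theorem}\label{thm:main}
Let $K$ be a $p$-adic field and $r\geq 1$. Suppose that $n\geq 16r$ if $p$ is odd, and that $n\geq 18r$ if $p=2$. Then any $r$ quadratic forms over $K$ in $n$ variables have a common non-trivial zero in $K^n$. In particular,
\[
4r\leq \beta(r;K)<18r .
\]
\end{theorem}

Section~\ref{sec:prel} fixes notation, and Section~\ref{sec:proof} contains the proof. Consequences are drawn in Section~\ref{sec:app}, and the remaining questions are discussed in Section~\ref{sec:disc}.

Artin's conjecture asserts in this setting that $\beta(r;K)=4r$; see the survey \cite{HB-icm}. It holds for $r\leq 2$. For general $r$, Ax and Kochen \cite{AK} proved it for $\Q_p$ with $p$ large in terms of $r$, and Heath-Brown \cite{HB-sys} proved it when the residue field has at least $(2r)^r$ elements. Much less was known for a fixed field and large $r$. Leep \cite{Leep} showed that $\beta(r;\Q_p)\leq 2r^2+2r$. Martin \cite{Martin} lowered this bound and suggested that the true growth may be linear. Heath-Brown \cite{HB-forms} then obtained $2r^2-16$ for even $r\geq 6$ and $2r^2-14$ for odd $r\geq 7$. We know of no earlier bound of size $o(r^2)$ for any $p$-adic field. Theorem~\ref{thm:main} settles the question of linear growth, and improves these bounds for all $r\geq 10$. It does not give Artin's constant $4$.

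The plan of the proof resembles that of Qiao's proof of a Ramsey theorem for alternating bilinear maps \cite{Qiao}, which builds on work of Sims and Weaver. Qiao passes to radicals of small codimension for as long as possible. If this does not produce a large totally-isotropic space, it ends at a map of large minimum degree, and that lower bound lets him extend a chain of vectors and forms one step at a time. We also restrict until no cheap restriction is left, and then use lower bounds on the codimensions of radicals to extend a chain. However, a greedy chain of vectors would cost quadratically many variables. Our chain consists of cohomology classes instead, and its construction (Steps 3 and 4) is the main new part of the paper.

Several ideas are borrowed. The $p$-adic form of the restriction process is the minimisation method of Birch and Lewis \cite{BL} and Heath-Brown \cite{HB-sys}. The latter paper also uses it to bound the dimension of the variety of low-rank forms. The closest precedent for our non-vanishing theorem, and our reason for expecting it, is Yu's theorem on permanents \cite{Yu}, which amounts to a statement of the same kind for diagonal forms in characteristic $3$. Further sources are named where they are used.

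\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Throughout, $k$ is an algebraic closure of $\F_p$, and $q$ is a power of $p$. The notation $U\leq V$ means that $U$ is a subspace of $V$. The empty set has dimension $-\infty$.

\subsection{Quadratic maps}
We regard $r$ quadratic forms over a field $\F$ as a map $Q=(Q_1,\dots,Q_r):\F^n\to\F^r$. Its \emph{polar map} is the symmetric bilinear map
\[
B(u,v)=Q(u+v)-Q(u)-Q(v).
\]
For $\lambda\in\F^r$ put $Q_\lambda=\sum_i\lambda_iQ_i$ and $B_\lambda=\sum_i\lambda_iB_i$. For $U,U'\leq\F^n$, let $B(U,U')\leq\F^r$ be the span of the vectors $B(u,u')$ with $u\in U$ and $u'\in U'$. A zero $x$ of $Q$ is \emph{non-singular} if the linear forms $B_1(x,\cdot),\dots,B_r(x,\cdot)$ are linearly independent. These forms are the rows of the Jacobian matrix at $x$.

The next notion takes the place of large minimum degree in \cite{Qiao}.

\begin{definition}
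The map $Q$ is \emph{$c$-robust over $\F$} if
$\codim U\geq c\cdot\codim B(U,U)$ for every $U\leq\F^n$.
\end{definition}

Thus a subspace on which $m$ independent combinations $B_\lambda$ vanish has codimension at least $cm$. The property can be lost when the field is extended.

\subsection{Level functions}\label{subsec:level}
Let $V$ be a finite-dimensional vector space. Given a basis $(v_i)$ and real numbers $a_i\geq0$, define $\alpha:V\to\R$ by $\alpha(0)=0$ and, for non-zero vectors,
\[
\alpha\Big(\sum_i c_iv_i\Big)=\max\{a_i\mid c_i\neq0\}.
\]
We call $\alpha$ a \emph{level function}, and say that the basis is \emph{adapted} to it. For $\theta\geq 0$, the sets $V_\theta=\{v\mid\alpha(v)\leq\theta\}$ form a chain of subspaces, which determines the multiset of the $a_i$. We put
\[
|\alpha|=\sum_i a_i=\int_0^\infty\codim V_\theta\,d\theta,
\qquad \|\alpha\|^2=\sum_i a_i^2 .
\]
Any two flags in $V$ are split by a common basis, so any two level functions have a common adapted basis.

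\subsection{Truncated polynomial algebras and Koszul complexes}\label{subsec:koszul}
For variables $x=(x_1,\dots,x_n)$, let
\[
A(x)=k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).
\]
The ideal is preserved by linear changes of variables, and it contains the $p$th power of every form of positive degree.

For quadratic forms $f_1,\dots,f_m\in k[x]$, let $E(f_1,\dots,f_m)$ be the exterior algebra over $A(x)$ on generators $e_1,\dots,e_m$. It carries the Koszul differential $\partial$, the $A(x)$-linear antiderivation with $\partial e_i=f_i$. We grade this algebra by \emph{weight}, where
\[
\text{each $x_i$ has weight $1$,}\qquad\text{each $e_i$ has weight $2-p$.}
\]
Then $\partial$ raises weights by $p$, and so does multiplication by $f_i^{p-1}e_i$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{A statement in characteristic $p$}
Most of the work goes into the following theorem.

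\begin{theorem}\label{thm:product}
Suppose that $Q=(Q_1,\dots,Q_r):k^n\to k^r$ is $4$-robust over $k$. Then for every power $q$ of $p$,
\[
(Q_1Q_2\cdots Q_r)^{q-1}\notin(x_1^q,\dots,x_n^q).
\]
\end{theorem}

The conclusion is the condition in Fedder's criterion for $F$-purity of a complete intersection \cite{Fedder}, although we shall not need that interpretation.

\subsection{Proof outline}
Let $\cO$ be the ring of integers of $K$, $\nu$ the normalised valuation, and $\F_q$ the residue field. Put $c=8$ if $p$ is odd and $c=9$ if $p=2$. Setting surplus variables to zero, we may take $n=2cr$. We assume that an anisotropic system exists, and reach a contradiction in five steps.

\begin{description}
\item[Step 1] produces an anisotropic system over $\cO$ whose reduction is $8$-robust over $\F_q$.
\item[Step 2] shows that if $Q$ is $8$-robust over $\F_q$, then the system $(Q(x),B(x,y))$ of $2r$ forms in $2n$ variables is $4$-robust over $k$.
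\item[Step 3] attaches a family of complexes to a $4$-robust system. By restricting to radicals, it shows that the members with non-zero $j$th cohomology form a set of dimension at most $j$.
\item[Step 4] uses this bound to build a chain of non-zero cohomology classes, one for each form. The last class gives Theorem~\ref{thm:product}.
\item[Step 5] applies Theorem~\ref{thm:product} to the system of Step 2. This gives a non-singular zero of the reduction, which lifts to $K$.
\end{description}

\subsection{Step 1}

\begin{lemma}\label{lem:min}
Let $n=2cr$, with $c$ as above. If there is an anisotropic quadratic map $K^n\to K^r$, then there is one with coefficients in $\cO$ whose reduction is $8$-robust over $\F_q$.
\end{lemma}

\begin{proof}
We first need a non-constant polynomial $I$ in the coefficients of a system that is invariant under $\SL_n\times\SL_r$. For $r=1$, take the determinant of the polar form. For $r\geq2$, the space of systems has dimension $rn(n+1)/2>n^2+r^2-2$, so Rosenlicht's theorem gives a non-constant invariant rational function over $\overline{\Q}$. Its numerator and denominator in lowest terms are invariant, because the group is connected and has no non-trivial characters. Taking invariants commutes with field extension, so we may choose $I$ with integer coefficients, and homogeneous of some degree $D>0$.

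Let $g\in\GL_n(K)$ and $h\in\GL_r(K)$. Over an algebraic closure of $K$, each is a scalar times a matrix of determinant one. Hence
\begin{equation}\label{eq:inv}
\nu\big(I(h^{-1}\circ Q\circ g)\big)=\nu(I(Q))+\frac{2D}{n}\big(\nu(\det g)-c\,\nu(\det h)\big).
\end{equation}

Since $\mathbb{P}^{n-1}(K)$ is compact, the anisotropic systems form an open set in the $p$-adic topology. This set is non-empty, so it contains a system with $I(Q)\neq0$, which we may scale to have coefficients in $\cO$. Among all such systems over $\cO$, choose $Q$ with $\nu(I(Q))$ least. Write $\bar Q$ and $\bar B$ for the reductions of $Q$ and its polar map.

Let $U\leq\F_q^n$ and $Z\leq\F_q^r$ satisfy $\bar Q(U)\subseteq Z$. Write their preimages in $\cO^n$ and $\cO^r$ as $g\cO^n$ and $h\cO^r$. Then $\nu(\det g)=\codim U$ and $\nu(\det h)=\codim Z$. The anisotropic map $h^{-1}\circ Q\circ g$ sends $\cO^n$ into $\cO^r$. So its coefficients, being values of the map or its polar map on basis vectors, lie in $\cO$. By minimality and \eqref{eq:inv},
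\begin{equation}\label{eq:min}
\codim U\geq c\cdot\codim Z .
\end{equation}

Now let $U$ be arbitrary, and put $Z=\bar B(U,U)$ and $m=\codim Z$. If $p$ is odd, then $\bar Q(u)=\frac12\bar B(u,u)\in Z$ for $u\in U$, and \eqref{eq:min} gives $\codim U\geq8m$. If $p=2$, then $\bar Q$ induces an additive map $U\to\F_q^r/Z$. Its kernel $U'$ is an $\F_q$-subspace, which by counting has codimension at most $m$ in $U$. Applying \eqref{eq:min} to $U'$ and $Z$ gives $\codim U+m\geq9m$.
\end{proof}

\subsection{Step 2}
The descent in the next proof is a special case of Kempf's argument for the rationality of optimal destabilising flags \cite{Kempf}. Derksen \cite{Derksen} used that argument in a similar way to study ranks of tensors under field extension.

\begin{lemma}\label{lem:double}
Let $Q:\F_q^n\to\F_q^r$ be $8$-robust over $\F_q$, with polar map $B$. Then the quadratic map $\widetilde Q(x,y)=(Q(x),B(x,y))$ is $4$-robust over $k$.
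\end{lemma}

\begin{proof}
Put $V=k^n$ and $W=k^r$. Call a pair of level functions $\alpha$ on $V$ and $\gamma$ on $W$ \emph{admissible} if
\[
\gamma(B(u,v))\leq\alpha(u)+\alpha(v)\quad\text{for all }u,v\in V.
\]
We claim that every admissible pair satisfies
\begin{equation}\label{eq:level}
|\alpha|\geq4|\gamma|.
\end{equation}

Consider $\Phi(\alpha,\gamma)=4|\gamma|-|\alpha|-\|\alpha\|^2-\|\gamma\|^2$. Fix bases $(v_i)$ and $(w_l)$, and give them levels $a_i$ and $b_l$. The resulting pair is admissible exactly when $b_l\leq a_i+a_j$ whenever $w_l$ occurs in $B(v_i,v_j)$. So the admissible vectors $(a,b)$ form a closed convex cone, and only finitely many cones arise as the bases vary. Hence $\Phi$ attains a maximum on the set of admissible pairs.

The maximising pair $(\alpha,\gamma)$ is unique. Indeed, two distinct maximising pairs could be written in common adapted bases, and the midpoint of their level vectors would have a larger value of $\Phi$ by strict concavity. The group $\mathrm{Gal}(k/\F_q)$ permutes the admissible pairs and preserves $\Phi$. Therefore the subspaces $V_\theta$ and $W_\theta$ belonging to the maximising pair are defined over $\F_q$.

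As $B(V_{\theta/2},V_{\theta/2})\leq W_\theta$, robustness over $\F_q$ gives $\codim V_{\theta/2}\geq8\codim W_\theta$. Integrating over $\theta$, we get $2|\alpha|\geq8|\gamma|$. So the maximum of $\Phi$ is at most $0$. For an arbitrary admissible pair we thus have $\Phi(\varepsilon\alpha,\varepsilon\gamma)\leq0$ for all $\varepsilon>0$. Dividing by $\varepsilon$ and letting $\varepsilon\to0$ proves \eqref{eq:level}.

The polar map of $\widetilde Q$ is
\[
\widetilde B\big((x,y),(x',y')\big)=\big(B(x,x'),\,B(x,y')+B(x',y)\big).
\]
Let $U\leq V\oplus V$ and $Z=\widetilde B(U,U)$. Let $U_1$ be the projection of $U$ to the first summand, and let $U_2=\{y\mid(0,y)\in U\}$. Define $Z_1,Z_2\leq W$ likewise. Then $B(U_1,U_1)\leq Z_1$ and $B(U_1,U_2)\leq Z_2$, so
\begin{equation}\label{eq:incl}
B(U_1\cap U_2,U_1\cap U_2)\leq Z_1\cap Z_2,\qquad
B(U_1\cap U_2,U_1+U_2)\leq Z_1+Z_2 .
\end{equation}
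Let $\alpha$ be $0$ on $U_1\cap U_2$, be $1$ on the rest of $U_1+U_2$, and be $2$ elsewhere. Define $\gamma$ from $Z_1$ and $Z_2$ in the same way. The pair is admissible by \eqref{eq:incl}. Moreover
\[
|\alpha|=\codim(U_1\cap U_2)+\codim(U_1+U_2)=\codim U_1+\codim U_2=\codim U,
\]
and similarly $|\gamma|=\codim Z$. The lemma now follows from \eqref{eq:level}.
\end{proof}

\subsection{Step 3}
In Steps 3 and 4, $Q:k^n\to k^r$ is any $4$-robust quadratic map, with no further condition on $n$ and $r$.

In $E=E(Q_1,\dots,Q_r)$, put $\omega_i=Q_i^{p-1}e_i$. For $t\in k^r$, define
\[
d_t=\partial+\sum_{i=1}^r t_i\omega_i ,
\]
where the $\omega_i$ act by left multiplication. We have $\partial\omega_i=Q_i^p=0$, and elements of exterior degree one have square zero. Hence $d_t^2=0$. For $j\in\Z$, let $C^j$ be the part of $E$ of weight $pj$. Then $(C,d_t)$ is a bounded complex of finite-dimensional vector spaces. Families of this kind are standard in the theory of support varieties \cite{Carlson,AB}; we need a quantitative statement for this particular one.

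\begin{proposition}\label{prop:fibres}
For every $j\in\Z$, the set $\{t\in k^r\mid H^j(C,d_t)\neq0\}$ has dimension at most $j$. In particular, it is empty for $j<0$.
\end{proposition}

The proof needs three lemmas. The first is the only place in Steps 3 and 4 where robustness is used directly. It follows the approach of \cite{HB-sys}.

\begin{lemma}\label{lem:radical}
Let $U\leq k^n$ have codimension $w$.
\begin{enumerate}
\item[(a)] For every $\rho\geq0$, the variety $\{\lambda\in k^r\mid\rk(B_\lambda|_U)\leq\rho\}$ has dimension at most $(w+\rho)/4$.
\item[(b)] If $p$ is odd, the zero set of $Q$ in $U$ has codimension at least $r-w/4$ in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Y$ be an irreducible component, and choose $\lambda\in Y$ at which the rank takes its largest value $\rho'\leq\rho$. The radical $U'$ of $B_\lambda|_U$ has codimension $w+\rho'$ in $k^n$. In a basis of $U$ that ends with a basis of $U'$, the matrix of $B_\lambda|_U$ is $\mathrm{diag}(M,0)$, with $M$ invertible of size $\rho'$. The minors of size $\rho'+1$ that border $M$ vanish on $Y$. Their derivatives at $\lambda$ in a direction $\mu$ are $\det M$ times the entries of $B_\mu|_{U'}$. So every tangent vector of $Y$ at $\lambda$ annihilates $B(U',U')$, and
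\[
\dim Y\leq\codim B(U',U')\leq(w+\rho')/4 .
\]

(b) Let $X$ be the zero set. Let $\F_\ell$ range over the finite fields over which $Q$, $U$ and the irreducible components of $X$ are all defined. For a non-trivial additive character $\psi$ of $\F_\ell$,
\[
|X(\F_\ell)|=\ell^{-r}\sum_{\lambda\in\F_\ell^r}\ \sum_{u\in U(\F_\ell)}\psi(Q_\lambda(u)).
\]
If $B_\lambda|_U$ has rank $\rho$, the inner Gauss sum has absolute value $\ell^{\dim U-\rho/2}$. By (a), there are $O(\ell^{(w+\rho)/4})$ such $\lambda$, with a constant independent of $\ell$. Hence $|X(\F_\ell)|=O(\ell^{\dim U-r+w/4})$. By the Lang--Weil estimate \cite{LW}, $|X(\F_\ell)|\geq(1-o(1))\ell^{\dim X}$ as $\ell\to\infty$, and (b) follows.
\end{proof}

The second lemma treats a single non-degenerate form.

\begin{lemma}\label{lem:one}
Let $T=y_1^2+\dots+y_\rho^2$ if $p$ is odd. Let $T=y_1y_2+y_3y_4+\dots+y_{\rho-1}y_\rho$, with $\rho$ even, if $p=2$. Then the cohomology of $E(T)=A(y)\oplus A(y)e$ under the differential $\partial+T^{p-1}e$ lies in weights at least
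\[
\tfrac12\rho(p-1)-(p-2).
\]
\end{lemma}

\begin{proof}
Consider finite-dimensional graded modules over $k[\tau]/(\tau^p)$, where $\deg\tau=2$. On a tensor product, $\tau$ acts as $\tau\otimes1+1\otimes\tau$. For $1\leq a\leq p$, let $J(a,b)$ be the cyclic module of dimension $a$ that lies in degrees $b-a+1,b-a+3,\dots,b+a-1$, and put $J(0,b)=0$. Say that a module is \emph{centred at $b$} if it is the direct sum of a graded free module and of modules $J(a,b)$ with $a<p$. By the Krull--Schmidt theorem, this property passes to direct summands.

We claim that if two modules are centred at $b$ and $b'$, then their tensor product is centred at $b+b'$. The tensor product of a free module with any module is free, as one sees by filtering the second factor with one-dimensional quotients. Next, for $1\leq a<p$ there is the familiar rule
\begin{equation}\label{eq:cg}
J(2,0)\otimes J(a,0)\cong J(a+1,0)\oplus J(a-1,0).
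\end{equation}
To check it, identify the left side with $k[u,v]/(u^2,v^a)$, where $\tau=u+v$ and $1$ has degree $-a$. Since $\tau^a=auv^{a-1}\neq0$ and $\tau^{a+1}=0$, the element $1$ generates $J(a+1,0)$. This submodule splits off because $k[\tau]/(\tau^{a+1})$ is self-injective. The quotient has dimension $a-1$ and is generated by $u$, so it is $J(a-1,0)$.

By \eqref{eq:cg}, tensoring with $J(2,0)$ preserves the property of being centred at $b$. Also by \eqref{eq:cg}, each $J(a,0)$ with $1\leq a<p$ is a direct summand of $J(2,0)^{\otimes(a-1)}$. The claim follows after shifting degrees.

Now let $\tau$ act on $A(y)$ as $T$. If $p$ is odd, $A(y)$ is the tensor product of $\rho$ copies of $k[y_1]/(y_1^p)$ with $\tau=y_1^2$. Splitting into even and odd powers shows that each copy is centred at $(p-1)/2$. If $p=2$, it is the tensor product of $\rho/2$ copies of $k[y_1,y_2]/(y_1^2,y_2^2)$ with $\tau=y_1y_2$. Each copy is the sum of a free module and two copies of $J(1,1)$. In both cases $A(y)$ is centred at $b=\rho(p-1)/2$.

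The differential sends $f+ge$ to $Tg+T^{p-1}fe$, so free summands contribute no cohomology. A summand $J(a,b)$ with $1\leq a<p$ contributes two classes. One is its generator, of weight $b-a+1$. The other is its top element times $e$, of weight $b+a-1-(p-2)$. Both weights are at least $b-(p-2)$.
\end{proof}

The third lemma will be applied to the remaining forms, restricted to a radical.

\begin{lemma}\label{lem:rest}
Let $f_1,\dots,f_m\in k[z]$ be quadratic forms and let $\delta\geq0$. If $p$ is odd, assume that their zero set has codimension at least $m-\delta$. Then the cohomology of $(E(f_1,\dots,f_m),\partial)$ lies in weights at least $-(p-2)\delta$.
\end{lemma}

\begin{proof}
For $p=2$ all weights are non-negative, so let $p$ be odd. Form the Koszul complex over $k[z]$ of the $f_i$ together with the $z_l^p$, and give weight $0$ to the exterior generators $\epsilon_l$ that map to $z_l^p$. As the $z_l^p$ form a regular sequence, the natural map from this complex to $E(f_1,\dots,f_m)$ is a weight-preserving quasi-isomorphism.

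Filter the complex by degree in the $\epsilon_l$. The first page of the spectral sequence is the Koszul homology of $f_1,\dots,f_m$ over $k[z]$, tensored with the exterior algebra on the $\epsilon_l$. This Koszul homology vanishes in exterior degrees greater than $m$ minus the height of the ideal $(f_1,\dots,f_m)$ \cite[Theorem 1.6.17]{BH}. So it is represented by elements of degree at most $\delta$ in the $e_i$, and these have weight at least $-(p-2)\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibres}]
For $t=0$, apply Lemma~\ref{lem:rest} with $\delta=0$, using Lemma~\ref{lem:radical}(b) with $U=k^n$. This gives $H^j(C,d_0)=0$ for $j<0$.

Let $t\neq0$. Write $t_i=\lambda_i^p$, and put $\rho=\rk B_\lambda$. Lemma~\ref{lem:radical}(a) gives $\rho\geq4$, because all multiples of $B_\lambda$ have rank at most $\rho$. We shall show that
\begin{equation}\label{eq:goal}
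\text{the cohomology of $(E,d_t)$ lies in weights at least $p\rho/4$.}
\end{equation}
Given this, $H^j(C,d_t)\neq0$ implies $\rk B_\lambda\leq4j$, also when $t=0$. By Lemma~\ref{lem:radical}(a), such $\lambda$ form a set of dimension at most $j$, and so do their images $t$. It remains to prove \eqref{eq:goal}.

\smallskip\noindent\emph{Singling out one form.}
Put $\omega=\sum_it_i\omega_i$ and $\omega'=Q_\lambda^{p-1}\sum_i\lambda_ie_i$. In the Koszul complex over a polynomial ring $k[X_1,\dots,X_r]$ with $\partial e_i=X_i$, the element
\[
\sum_i\lambda_i^pX_i^{p-1}e_i-\Big(\sum_i\lambda_iX_i\Big)^{p-1}\sum_i\lambda_ie_i
\]
is a cycle of exterior degree one. So it is the boundary of some $\sum_{i<l}\eta_{il}(X)e_ie_l$, with each $\eta_{il}$ homogeneous of degree $p-2$. Set
\[
\eta=\sum_{i<l}\eta_{il}(Q)e_ie_l,\qquad G=\prod_{i<l}\big(1+\eta_{il}(Q)e_ie_l\big).
\]
Then $\partial\eta=\omega-\omega'$, and $G$ is a central unit of $E$ of weight $0$. Since $e_ie_l\,\partial(e_ie_l)=0$, we have $\partial G=G\,\partial\eta$. Therefore
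\[
(\partial+\omega')(G\xi)=G\,(\partial+\omega)\xi\quad\text{for all }\xi\in E .
\]
So we may replace $d_t$ by $\partial+\omega'$. After a linear change of the $e_i$, and the same change of the $Q_i$, we may assume that $Q_\lambda=Q_1$ and that the differential is $\partial+Q_1^{p-1}e_1$.

\smallskip\noindent\emph{Passing to the radical.}
Choose coordinates $x=(y,z)$, with $y=(y_1,\dots,y_\rho)$, such that the radical of $B_1$ is $U=\{y=0\}$ and $Q_1=T(y)$ in $A(x)$. Here $T$ is the form of Lemma~\ref{lem:one}. This is possible for $p=2$ as well, since then $B_1$ is alternating and squares of variables vanish in $A(x)$.

For $s\in k$, let $\partial_s$ be the $A(x)$-linear antiderivation with
\[
\partial_se_1=T(y),\qquad \partial_se_i=Q_i(sy,z)\quad(i\geq2),
\]
and put $D_s=\partial_s+T^{p-1}e_1$. Our differential is $D_1$. For $s\neq0$, consider the automorphism of $E$ that fixes $y$ and $e_1$, sends $z$ to $s^{-1}z$, and sends $e_i$ to $s^{-2}e_i$ for $i\geq2$. It preserves weights and conjugates $D_1$ to $D_s$. Ranks of matrices cannot increase under specialisation, so $D_1$ is exact in every weight in which $D_0$ is exact.

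Now $(E,D_0)$ is the tensor product of the complex of Lemma~\ref{lem:one} and the Koszul complex $E(Q_2|_U,\dots,Q_r|_U)$. If $p$ is odd, then $Q_1$ vanishes on $U$. By Lemma~\ref{lem:radical}(b), the zero set of the other $r-1$ forms then has codimension at least $r-\rho/4$ in $U$. So for every $p$, Lemma~\ref{lem:rest} applies with $\delta=\rho/4-1$. By the K\"unneth formula, the cohomology of $D_0$ lies in weights at least
\[
\frac{\rho(p-1)}2-(p-2)-(p-2)\Big(\frac\rho4-1\Big)=\frac{p\rho}4 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Step 4}
We pass from individual values of $t$ to the whole family by a variant of the acyclicity lemma of Peskine and Szpiro \cite{PS}.

\begin{lemma}\label{lem:acyclic}
Let $N$ be a bounded cochain complex of finitely generated free modules over $P=k[t_1,\dots,t_m]$. For each $j$, suppose that the points of $k^m$ at which the specialisation of $N$ has non-zero $j$th cohomology form a set of dimension at most $j$. Then $H^j(N)=0$ for all $j<m$.
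\end{lemma}

\begin{proof}
We may assume that $N$ is not exact. Let $i$ be least with $H^i(N)\neq0$, and let $\mathfrak p$ be an associated prime of $H^i(N)$, of height $h$. Then $H^i(N_{\mathfrak p})$ contains a non-zero element killed by $\mathfrak p$. Let $u_1,\dots,u_h$ be a regular system of parameters of $P_{\mathfrak p}$.

The long exact sequence for multiplication by $u_1$ shows that $N_{\mathfrak p}/u_1N_{\mathfrak p}$ has no cohomology below degree $i-1$. It also identifies the cohomology in degree $i-1$ with the kernel of $u_1$ on $H^i(N_{\mathfrak p})$, which again contains a non-zero element killed by $\mathfrak p$. Repeating this with $u_2,\dots,u_h$, we obtain
\[
H^{i-h}\big(N\otimes_P P_{\mathfrak p}/\mathfrak pP_{\mathfrak p}\big)\neq0 .
\]
Ranks cannot increase under specialisation, so there is non-zero cohomology in degree $i-h$ at every point of the variety of $\mathfrak p$. That variety has dimension $m-h$. The hypothesis gives $m-h\leq i-h$, that is, $i\geq m$.
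\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Treat $t_1,\dots,t_r$ as indeterminates. For $0\leq m\leq r$, let $N_m=C\otimes k[t_1,\dots,t_m]$, with differential $\partial+\sum_{i\leq m}t_i\omega_i$. Its specialisations are among the complexes $(C,d_t)$. So Proposition~\ref{prop:fibres} and Lemma~\ref{lem:acyclic} give
\begin{equation}\label{eq:vanish}
H^{m-1}(N_m)=0 .
\end{equation}

Put $\zeta_0=1$ and $\zeta_m=\omega_m\cdots\omega_1\in C^m$. Then $\zeta_m$ is a cocycle of $N_m$, since $\partial\omega_i=0$ for all $i$, and $\omega_i\zeta_m=0$ for $i\leq m$. We show by induction that its class in $H^m(N_m)$ is non-zero.

For $m=0$ this holds because the image of $\partial$ lies in the ideal generated by $x_1,\dots,x_n$. For $m\geq1$, consider the exact sequence of complexes
\[
0\longrightarrow N_m\xrightarrow{\ t_m\ }N_m\longrightarrow N_{m-1}\longrightarrow0 .
\]
By \eqref{eq:vanish}, the connecting map $H^{m-1}(N_{m-1})\to H^m(N_m)$ is injective. The differential of $N_m$ sends $\zeta_{m-1}$ to $t_m\zeta_m$. So the connecting map sends the class of $\zeta_{m-1}$ to the class of $\zeta_m$, which completes the induction.

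Put $f=Q_1\cdots Q_r$. Since $\zeta_r=f^{p-1}e_r\cdots e_1$ is non-zero, the theorem holds for $q=p$.

Suppose that it holds for $q$; we prove it for $pq$. The ring $k[x]$ is free over its subring of $p$th powers, with basis the monomials $x^a$ for $a\in\{0,\dots,p-1\}^n$. Write $f^{p-1}=\sum_ax^ag_a^p$, where the $g_a$ are homogeneous. By the case $q=p$, some $g_a$ is a non-zero constant. Now
\[
f^{pq-1}=\sum_ax^a\,(g_af^{q-1})^p .
\]
If this lay in $(x_1^{pq},\dots,x_n^{pq})$, then every $g_af^{q-1}$ would lie in $(x_1^q,\dots,x_n^q)$. So would $f^{q-1}$, contrary to assumption.
\end{proof}

\subsection{Step 5}

\begin{lemma}\label{lem:zero}
If $Q:\F_q^n\to\F_q^r$ is $8$-robust over $\F_q$, then $Q$ has a non-singular zero in $\F_q^n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:double} and Theorem~\ref{thm:product}, the polynomial
\[
\prod_{i=1}^rQ_i(x)^{q-1}\cdot\prod_{i=1}^rB_i(x,y)^{q-1}
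\]
contains a monomial $x^ay^b$ whose exponents are all less than $q$. Let $h(x)$ be the coefficient of $y^b$ in $\prod_iB_i(x,y)^{q-1}$. It is a homogeneous polynomial, so $x^a$ occurs in the homogeneous part of top degree of
\[
F(x)=h(x)\prod_{i=1}^r\big(1-Q_i(x)^{q-1}\big).
\]
Reduction modulo the polynomials $x_l^q-x_l$ lowers the degree of every monomial that it changes. So it does not alter the coefficient of $x^a$, and $F$ is not the zero function on $\F_q^n$. Choose $\xi\in\F_q^n$ with $F(\xi)\neq0$. Then $Q(\xi)=0$ and $h(\xi)\neq0$.

Put $L_i(y)=B_i(\xi,y)$. As $h(\xi)\neq0$, the product $\prod_iL_i^{q-1}$ is non-zero in $\F_q[y]/(y_1^q,\dots,y_n^q)$. In that ring $L_i^q=0$ for each $i$. If some $L_j$ were a linear combination of the others, then $L_j\prod_{i\neq j}L_i^{q-1}$ would vanish there, and so would the whole product. Hence the $L_i$ are linearly independent.
\end{proof}

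Apply Lemma~\ref{lem:zero} to the reduction of the anisotropic system given by Lemma~\ref{lem:min}. The resulting non-singular zero is a non-zero vector, and by Hensel's lemma it lifts to a zero in $\cO^n$. This contradicts anisotropy, and Theorem~\ref{thm:main} is proved.\hfill$\square$

\section{Applications of Theorem~\ref{thm:main}}\label{sec:app}

In this section $c_p=16$ for odd $p$, and $c_2=18$.

\subsection{Linear spaces of zeros}
Passing to radicals, as in the first step of \cite{Qiao}, turns single zeros into subspaces.

\begin{corollary}
Let $K$ be a $p$-adic field, $s\geq1$, and $n\geq c_pr+(r+1)(s-1)$. Then any $r$ quadratic forms on $K^n$ vanish on a common subspace of dimension $s$.
\end{corollary}

\begin{proof}
By induction, the forms vanish on a subspace $S$ of dimension $s-1$. The space $S'=\{v\mid B(v,u)=0\text{ for all }u\in S\}$ contains $S$ and has codimension at most $r(s-1)$. A complement of $S$ in $S'$ has dimension at least $c_pr$, so it contains a non-trivial zero $v$. The forms vanish on $S+Kv$.
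\end{proof}

\subsection{Function fields}
Unlike a quadratic bound, a linear bound can be carried through the classical argument of Tsen and Lang \cite{Lang}.

\begin{corollary}
Let $L$ be an extension of a $p$-adic field, of finite transcendence degree $m$. Then $\beta(r;L)\leq2^mc_pr$ for all $r$.
\end{corollary}

\begin{proof}
Suppose that a field $F$ satisfies $\beta(r;F)\leq ar$ for all $r$. Over an extension of degree $e$, a system of $r$ forms in $n$ variables becomes a system of $er$ forms in $en$ variables over $F$. So the same bound holds for every algebraic extension of $F$.

Next take $r$ forms in $n>2ar$ variables over $F(X)$. We may assume that their coefficients are polynomials of degree at most $e$. A zero whose coordinates are polynomials of degree at most $D$ is given by $r(2D+e+1)$ quadratic equations over $F$ in $n(D+1)$ unknowns. For large $D$ we have $n(D+1)>ar(2D+e+1)$, so a non-trivial zero exists. Thus $\beta(r;F(X))\leq2ar$, and the corollary follows by induction on $m$.
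\end{proof}

\subsection{Quartic forms}
Dumke \cite{Dumke} proved that a quartic form over $\Q_p$ in at least $3192$ variables has a non-trivial zero. His proof ends with a system of quadratic forms, so Theorem~\ref{thm:main} can be substituted into it.

\begin{corollary}
For every prime $p$, every quartic form over $\Q_p$ in at least $1070$ variables has a non-trivial zero.
\end{corollary}

\begin{proof}
For odd $p$, already $313$ variables suffice \cite{HB-forms}. Let $V(a,b,e)$ be the largest number of variables in a system of $a$ cubic, $b$ quadratic and $e$ linear forms over $\Q_2$ with no non-trivial zero. By \cite[Lemma 5]{Dumke}, a quartic form over $\Q_2$ in more than $\max\{V(4,10,20),V(3,18,56)\}$ variables has a non-trivial zero. By \cite[Lemma 6]{Dumke}, $V(a,b,e)\leq V(a-1,3a+b,3a+3b+e)$ for $a\geq1$. So both terms of the maximum are at most
\[
V(3,22,62)\leq V(2,31,137)\leq V(1,37,236)\leq V(0,40,350).
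\]
The last number is at most $\beta(40;\Q_2)+350\leq719+350=1069$.
\end{proof}

\subsection{Rational points on intersections of quadrics}
Rydin Myerson \cite{RM} proved the Hasse principle for smooth complete intersections of $r$ quadrics in $\mathbb{P}^{n-1}_{\Q}$ when $n\geq9r$. Theorem~\ref{thm:main} supplies the $p$-adic points in a range that is also linear in $r$, and the two results together give the following.

\begin{corollary}
Let $X\subseteq\mathbb{P}^{n-1}_{\Q}$ be a smooth complete intersection of $r$ quadrics, where $n\geq18r$. Then $X$ has a rational point if and only if it has a real point.
\end{corollary}

\section{Discussions: Theorem~\ref{thm:main} and Artin's conjecture}\label{sec:disc}

\subsection{Counting points and measuring dimensions}
Heath-Brown \cite{HB-sys} finds a non-singular zero of the reduction by counting. This requires estimates for the number of $\F_q$-points on the varieties in Lemma~\ref{lem:radical}(a). Such estimates depend on the degrees of those varieties, which forces $q$ to grow with $r$. Lemma~\ref{lem:acyclic} depends only on their dimensions. We count points only in Lemma~\ref{lem:radical}(b), where the field may be taken as large as we like. This is why Lemma~\ref{lem:zero} holds even over $\F_2$.

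\subsection{The constant}
The constant $16$ is a product $2\cdot2\cdot4$. The first factor is the degree of the forms, which enters through \eqref{eq:inv}. The second is paid in Lemma~\ref{lem:double}, and covers both the passage from $\F_q$ to $k$ and the demand that the zero be non-singular. The third is the robustness required in Theorem~\ref{thm:product}. We do not know whether the last two can be lowered, and the equality $\beta(r;K)=4r$ remains open for small residue fields.

Placing systems in disjoint variables shows that $\beta(r;K)$ is superadditive in $r$. By Fekete's lemma and Theorem~\ref{thm:main}, the limit
\[
\lim_{r\to\infty}\frac{\beta(r;K)}{r}=\sup_{r\geq1}\frac{\beta(r;K)}{r}
\]
exists and lies between $4$ and $c_p$. Artin's conjecture for systems of quadratic forms over $K$ is the assertion that this limit equals $4$.

\subsection{Forms of higher degree}
For $r$ cubic forms over $\Q_p$ with $p\geq5$, Dietmann \cite{Dietmann} recently showed that $127r^2$ variables suffice. Step 3 relies on the fact that the singular locus of a quadratic form is a linear space, so our proof does not extend directly to higher degrees.

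\begin{question}
Fix a $p$-adic field $K$ and a degree $d\geq3$. Is there a constant $C$ such that, for every $r$, any $r$ forms of degree $d$ over $K$ in at least $Cr$ variables have a common non-trivial zero?
\end{question}

\end{document}
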